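\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cL}{\mathcal L}
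\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ba}{\mathbf a}\newcommand{\br}{\mathbf r}
\newcommand{\bal}{\boldsymbol\alpha}\newcommand{\bbe}{\boldsymbol\beta}
\newcommand{\bga}{\boldsymbol\gamma}\newcommand{\bde}{\boldsymbol\delta}
\newcommand{\bla}{{\boldsymbol\lambda}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Long mollifiers and the ratios conjecture]
{Long mollifiers and the ratios conjecture for\\ automorphic $L$-functions on GL($n$)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the ratios conjecture for the harmonically weighted family of unramified cusp forms on GL($n$), $n\to\infty$, over a fixed function field of genus at least $2$ with at least $11$ constants. The number of factors is arbitrary, and the denominators may be closer to the critical line than the mean spacing of the zeros.
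\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ratios conjecture of Conrey--Farmer--Zirnbauer \cite{CFZ}, which extends a conjecture of Farmer \cite{Fa}, predicts the average over a family of any quotient of products of $L$-functions. If the logarithm of the conductor is of size $N$, the formula is expected to hold with the denominators at distance $\gg1/N$ from the critical line. In that range it governs the local statistics of the zeros and the moments with mollifiers of any length \cite{CS}.

Over function fields, the limit of a large constant field $\mathbb F_q$ can be treated by the methods of Katz--Sarnak \cite{KS}. For fixed $q$, the strongest results concern quadratic characters, where the conjecture was formulated in \cite{AK}. Bui--Florea--Keating \cite{BFK} treat $k$ factors over $k$ factors for $k\le3$, at distance $N^{-1/(2k)+\varepsilon}$; see also \cite{Fl} for negative moments. Using the homological stability theorems of \cite{BDPW,MPPRW}, Wang \cite{Wa} allows any number of factors when $q$ is large in terms of that number, at a fixed distance $q^{-\delta}$. He points out that at distance $\asymp1/N$ even the average of $1/L$ is open. For the Riemann zeta function, Ye \cite{Ye} has recently reached distance $(\log T)^{-1/2+\varepsilon}$ for two factors over two, on the Riemann hypothesis. In this paper we cover any number of factors and the whole predicted range of shifts, for a family of growing rank (Theorem \ref{main}). We know of no earlier result of this kind for any family.

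We first fix some notation. Let $X$ be a smooth, projective, geometrically connected curve of genus at least $2$ over $\mathbb F_q$. Let $F$ be its function field, $\zeta_X$ its zeta function and $\Omega$ its canonical bundle, and put
\[
\kappa=\deg\Omega,\qquad N=\kappa n .
\]
The family consists of all unitary, everywhere unramified, cuspidal automorphic representations $\pi$ of $GL_n$ over $F$. For these,
\[
L(s,\pi)=\det(1-q^{1/2-s}\Theta_\pi),\qquad \Theta_\pi\in U(N).
\]
The family is a finite union of circles $\{\pi\otimes e^{i\theta\deg\det}\}$. We give it the harmonic measure
\[
\dd\nu_n(\pi)=\frac{q^{-\kappa n^2/2}}{(q-1)L^*(\pi)}\frac{\dd\theta}{2\pi},
\qquad L^*(\pi)=\lim_{s\to1}(1-q^{1-s})L(s,\pi\times\tilde\pi),
\]
each circle being traversed once. For finite, possibly empty, tuples of shifts $\bal,\bbe,\bga,\bde$, let
\[
R_\pi=\frac{\prod_{\alpha\in\bal}L(\frac12+\alpha,\pi)\prod_{\beta\in\bbe}L(\frac12+\beta,\tilde\pi)}
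{\prod_{\gamma\in\bga}L(\frac12+\gamma,\pi)\prod_{\delta\in\bde}L(\frac12+\delta,\tilde\pi)},
\qquad
Y(\bal,\bbe)=\frac{\prod_{\alpha,\beta}\zeta_X(1+\alpha+\beta)\prod_{\gamma,\delta}\zeta_X(1+\gamma+\delta)}
{\prod_{\alpha,\delta}\zeta_X(1+\alpha+\delta)\prod_{\gamma,\beta}\zeta_X(1+\gamma+\beta)}.
\]
The predicted main term is
\[
\cM=\sum_{\substack{\bal'\subset\bal,\ \bbe'\subset\bbe\\ \#\bal'=\#\bbe'}}
q^{-N(\sum\bal'+\sum\bbe')}\,
Y\big((\bal\setminus\bal')\cup(-\bbe'),\ (\bbe\setminus\bbe')\cup(-\bal')\big).
\]
The poles of the individual terms cancel in the range considered below. Put $\cQ=\prod_{\alpha\in\bal\cup\bbe}\max(1,q^{-N\Re\alpha})$. This is the factor by which the functional equation enlarges the numerator to the left of the critical line. Our main result is the following.

\begin{theorem}\label{main}
Let $q\ge11$, and fix $X$ and the number of shifts. There is $c>0$ such that, as $n\to\infty$,
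\[
\int R_\pi\dd\nu_n(\pi)=\cM+O\Big(N^{O(1)}\cQ\,\exp\big(-cN\min(\epsilon^{1/2},\,\epsilon N^{1/6})\big)\Big),
\]
uniformly for $N^{-7/6}\le\epsilon\le1$, $|\Re\alpha|,|\Re\beta|\le\frac14$ and $\Re\gamma,\Re\delta\ge\epsilon$.
\end{theorem}

\begin{remark}
For fixed $\epsilon$ we save a power of the conductor $q^N$. An arbitrarily large power cannot be saved: with one $\alpha$ and one $\delta$, the average is a polynomial of degree at most $N$ in $q^{-\alpha}$, whereas $\cM=1/\zeta_X(1+\alpha+\delta)$ has poles. For $\epsilon\asymp1/N$ we save $\exp(-cN^{1/6})$. This falls short of a power of the conductor, but it is smaller than every power of $1/N$. The formula persists below the mean spacing. For instance, for each fixed integer $k\ge0$,
\[
\int|L(\tfrac12+\gamma,\pi)|^{-2k}\dd\nu_n(\pi)=\zeta_X(1+2\gamma)^{k^2}+o(1)\qquad(\gamma\ge N^{-8/7}).
\]
The case $k=0$ shows that the mass of $\nu_n$ tends to $1$. No further Euler product appears in $\cM$, because the local integrals over $U(n)$ in the recipe of \cite{CFZ} tend to the Euler factors of $Y$; see \eqref{cauchy}.
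\end{remark}

As an application we obtain the pair correlation of the zeros with no restriction on the Fourier support, including lower order terms of the kind predicted by Bogomolny--Keating \cite{BK}. Define $Z$ by $Z(q^{-s})=\zeta_X(1+s)$, and let $\varrho=\lim_{w\to1}(1-w)Z(w)$. Write $Z(w)Z(1/w)/\varrho^2=\sum_{t\in\mathbb Z}c_tw^t$ for $1/q<|w|<1$.

\begin{corollary}\label{pair}
Let $q\ge11$ and $B>0$. There is $c>0$ such that, for $1\le j\le BN$,
\[
\int|\tr\Theta_\pi^j|^2\dd\nu_n(\pi)=j\,\frac{\#X(\mathbb F_{q^j})}{q^j}+c_{j-N}+O(e^{-cN})=\min(j,N)+O(1).
\]
\end{corollary}

We now describe the plan of the paper and deduce Theorem \ref{main}. In \S\ref{sec:prelim} we collect facts on $L$-functions and vector bundles, and write the Kuznetsov formula as a sum over bundles with two sections. Regard $\int R_\pi\dd\nu_n$ and $\cM$ as power series in the variables $q^{-\gamma}$ and $q^{-\delta}$. Truncating at degree $d$ in each variable replaces each $1/L$ by a mollifier of length $q^d$. The next two propositions are proved in \S\S\ref{sec:second}--\ref{sec:higher} and in \S\ref{sec:neg}, respectively. In both, $q\ge11$ and $|\Re\alpha|,|\Re\beta|\le\frac14$.

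\begin{proposition}\label{mollified}
Let $N\le d\le N^{7/6}$. Every Taylor coefficient of $\int R_\pi\dd\nu_n-\cM$ whose exponents are all at most $d$ is
$O(N^{O(1)}\cQ\, e^{-cN^2/d})$.
\end{proposition}

\begin{proposition}\label{negative}
If all $\Re\gamma,\Re\delta\ge N^{-2}$, then $\int|R_\pi|\dd\nu_n+|\cM|\ll N^{O(1)}\cQ$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{negative} and Cauchy's estimate, the terms of the Taylor series with some exponent above $d$ contribute $O(N^{O(1)}\cQ\,q^{-\epsilon d/2})$. Apply Proposition \ref{mollified} to the other terms, and take $d=\min(N\epsilon^{-1/2},N^{7/6})$.
\end{proof}

The main point is that our mollifiers are longer than any fixed power of the conductor. The off-diagonal terms of the Kuznetsov formula come from bundles with two independent sections, and we must show that a mollifier puts little mass on them. To do so we move the same Dirichlet polynomial to a much smaller rank, where these bundles become very unstable. Their automorphisms then prevent cancellation in an auxiliary Poincar\'e series. The norm of that series can be bounded by the Riemann hypothesis, because the conductor in the smaller rank is small.

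The passage from diagonal terms to $\cM$ in \S\ref{sec:higher} uses multiplication by a Vandermonde determinant, as in Sawin \cite{Sa}; compare Bump--Gamburd \cite{BG}. The division of the problem into a truncated part and a bound for negative moments follows \cite{BFK}.

In what follows $n$ is large, and $c>0$ is a constant that may change from line to line. Constants may depend on $X$ and on the number of factors. We write $x\lessapprox y$ for $x\le\exp(O(N^{3/4}))\,y$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Automorphic $L$-functions}
We call an isobaric sum of unitary cuspidal representations \emph{generic}, and we put $\cL(u,\pi)=L(s,\pi)$ for $u=q^{1/2-s}$. The following facts are consequences of the theorems of L.~Lafforgue \cite{La} and Deligne \cite{De}, together with the Grothendieck--Ogg--Shafarevich formula.

Let $\pi$ be generic on $GL_m$, with conductor $\mathfrak f$. Its Euler factor at a place $v$ is $\prod_{i\le m}(1-t_iq_v^{-s})^{-1}$ with $|t_i|\le1$, where $q_v=q^{\deg v}$. For some $p\le m$,
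\begin{equation}\label{RH}
\cL(u,\pi)=\frac{\prod_{i=1}^{\kappa m+\deg\mathfrak f+2p}(1-z_iu)}{\prod_{i=1}^p(1-q^{1/2}w_iu)(1-q^{-1/2}w_iu)},
\qquad|z_i|=|w_i|=1.
\end{equation}
If $\pi_1,\pi_2$ are unitary, unramified and cuspidal, of ranks $n_1,n_2$, then
\begin{equation}\label{RS}
L(s,\pi_1\times\tilde\pi_2)=\frac{\prod_{i=1}^{\kappa n_1n_2+2p}(1-z_iq^{1/2-s})}{(1-wq^{-ps})(1-wq^{p-ps})},
\qquad|z_i|=|w|=1.
\end{equation}
Here $0\le p\le n_1$, the denominator is omitted when $p=0$, and $p=0$ if $n_1\ne n_2$. The rational function $Z(w)$ has denominator $(1-w)(1-w/q)$, and its zeros lie on $|w|=q^{1/2}$.

\subsection{Dirichlet polynomials}
Let $\cH$ be the tensor product, over all places $v$, of the complex algebra of symmetric functions. Give it the inner product for which the products of Schur functions $s_\bla=\prod_vs_{\lambda_v}$ are orthonormal, and grade it by $\deg\bla=\sum_v|\lambda_v|\deg v$. Let $f_{\le m}$ be the projection of $f\in\cH$ to the span of those $s_\bla$ in which every $\lambda_v$ has at most $m$ rows. Evaluating $f$ at Satake parameters defines $f(\pi)$.

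The universal $L$-function and its inverse are
\[
\cL(u)=\prod_v\sum_{r\ge0}s_{(r),v}\,(q^{-1/2}u)^{r\deg v}=\sum_rA_ru^r,
\qquad
\frac1{\cL(u)}=\prod_v\sum_{r\ge0}(-1)^rs_{(1^r),v}\,(q^{-1/2}u)^{r\deg v}=\sum_rM_ru^r .
\]
For a finite set $S$ of places, $\cL_S$ and $\cL^S$ denote the products over $v\in S$ and $v\notin S$. For signs $e_i,e_j'=\pm1$ and $|u_i|,|u_j'|<1$, the Cauchy identities \cite[I.4]{Ma} give
\begin{equation}\label{cauchy}
\Big\langle\prod_i\cL(u_i)^{e_i},\ \prod_j\cL(\overline{u'_j})^{e'_j}\Big\rangle=\prod_{i,j}Z(u_iu_j')^{e_ie_j'}.
\end{equation}

\begin{lemma}\label{norms}
Let $h$ be a product of boundedly many of the $A_r$ and $M_r$, of degree at most $d$, where $d\ge2$. Then $\|h\|\ll d^{O(1)}$, and $\|h-h_{\le m}\|\ll d^{O(1)}q^{-m/4}$ for $m\ge2$.
\end{lemma}

\begin{proof}
The element $h$ is a Taylor coefficient of $G=\prod_i\cL(u_i)^{\pm1}$. Take $|u_i|=1-1/d$, so that $\|G\|\ll d^{O(1)}$ by \eqref{cauchy}. We have $G=\bigotimes_vG_v$ with $\|G_v\|\ge1$, and the part of $G_v$ with $|\lambda_v|=r$ has squared norm at most $(r+1)^{O(1)}q_v^{-r}$. Hence
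\[
\|G-G_{\le m}\|^2\le\|G\|^2\sum_v\sum_{r>m}(r+1)^{O(1)}q_v^{-r}\ll\|G\|^2q^{-m/2}.
\]
Both claims follow from Cauchy's estimate.
\end{proof}

\subsection{Vector bundles}
Unramified automorphic functions on $GL_n$ are functions on the set of rank $n$ vector bundles on $X$. In all $L^2$-norms, a bundle, possibly with extra structure, has mass $1/|\Aut|$. Let $\mu_1(\cE)\ge\dots\ge\mu_n(\cE)$ be the Harder--Narasimhan slopes of $\cE$, repeated according to rank. A \emph{gap} is an index $i$ with $\mu_i-\mu_{i+1}>\kappa$.

At a gap, the corresponding subbundle $\cA$ and the quotient $\cB$ satisfy $\Ext^1(\cB,\cA)=0$, by Serre duality. So $\cE=\cA\oplus\cB$, and any function takes at $\cE$ the value of its constant term at $(\cA,\cB)$, that is, of its average over $\Ext^1(\cB,\cA)$. In particular, cusp forms are supported on the set $\cC$ of bundles with no gap.

We also use three standard facts. First, $h^0(\cE)\le\sum_{\mu_i\ge0}(\mu_i+1)$. Second, $\cE$ is globally generated if $\mu_n>\kappa+1$. Third, $\mu_1(\cE)\le\max(\mu_1(\cA),\mu_1(\cE/\cA))$ for every proper nonzero subbundle $\cA$.

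\subsection{The Poincar\'e series}
We follow \cite[\S2]{FGKV}, after a twist by $\Omega^{1-n}$. Each $f\in\cH$ defines a Hecke operator $T_f$, which acts on $\pi$ by $f(\pi)$. If $f$ is homogeneous of degree $d$, then $T_f\varphi(\cE)$ is a weighted sum of $\varphi(\cE')$ over the subsheaves $\cE'\subset\cE$ of colength $d$.

Let $\mathsf U$ be the upper unipotent subgroup, and $\mathsf P$ the stabilizer of the first basis vector. Unramified $\mathsf P(F)$-invariant functions are functions of pairs $(\cE,s)$, where $s$ is a nonzero rational section. Unramified $\mathsf U(F)$-invariant functions are functions of bundles with a complete flag and identifications $\cE_i/\cE_{i-1}=\Omega^{1-i}(D_i)$, where the $D_i$ are divisors.

Fix a nontrivial character $\psi$ of $\mathbb F_q$. Whittaker functions are supported on the strata with $D_1\le\dots\le D_n$, and each such stratum carries exactly one up to scalars. Let $W_\bla$ be the one of norm $1$ which is positive at the split bundle, where $\lambda_v=(D_n(v),\dots,D_1(v))$. The Shintani--Casselman--Shalika formula \cite[Theorem 2.1]{FGKV} says that $T_{s_\bla}W_0=W_\bla$ when all $\lambda_v$ are partitions with at most $n$ rows. Put
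\[
\Phi_f=\Phi_f^{(n)}=\sum_{\mathsf U(F)\backslash\mathsf P(F)}T_fW_0 .
\]
This function has finite support and vanishes unless $s\in H^0(\cE)$. We set $\Phi_f(\cE,0)=0$, so that $\|\Phi_f\|^2=\sum_\cE|\Aut\cE|^{-1}\sum_{s\in H^0(\cE)}|\Phi_f(\cE,s)|^2$. It has the following properties.

\begin{enumerate}
\item[(P1)] $\Phi_f$ is cuspidal \cite[Theorem 2.2]{FGKV}. Hence $\Phi_f(\cE,s)=0$ if $s$ lies in the subbundle defined by a gap.
\item[(P2)] $\langle\Phi_f,\Phi_g\rangle=\langle f_{\le n},g_{\le n}\rangle$, by unfolding.
\item[(P3)] $\Phi_{fg}=T_f\Phi_g$. Call a successive extension of $\cO,\Omega^{-1},\dots,\Omega^{1-n}$, in this order, a \emph{tower}. If $f$ is homogeneous of degree $d$, then every bundle in the support of $\Phi_f$ contains a tower with colength $d$. Its degree is therefore $d-\kappa\binom n2$.
\item[(P4)] If $f=f_{\le m}$, then $\Phi_f^{(m+1)}=\cI\Phi_f^{(m)}$, where $\cI$ is the partial Fourier transform used by Laumon \cite{Lau}.
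\end{enumerate}

We recall the definition of $\cI$. The value $\cI\Phi(\cE^+,s^+)$ is zero unless $s^+$ vanishes nowhere. In that case $s^+$ defines an extension $0\to\cO\to\cE^+\to\cE\otimes\Omega^{-1}\to0$, with class $\tau\in\Ext^1(\cE,\Omega)=H^0(\cE)^*$, and
\[
\cI\Phi(\cE^+,s^+)=q^{-\chi(\cE)/2}\sum_{s\in H^0(\cE)}\psi(\tau(s))\,\Phi(\cE,s).
\]
Each extension has $q^{h^1(\cE)}$ automorphisms. So Plancherel's formula shows that $\cI$ is an isometry on all functions $\Phi$, cuspidal or not. For $f=s_\bla$, the two sides of (P4) are positive multiples of the same sum over flags, and both have norm $1$. This proves (P4).

\subsection{The Kuznetsov formula}
Put $P_f(\cE)=(q-1)^{-1/2}\sum_s\Phi_f(\cE,s)$, so that $P_f=T_fP_1$. If $h^0(\cE)=1$, then
\begin{equation}\label{diag}
P_f(\cE)\overline{P_g(\cE)}=\sum_s\Phi_f(\cE,s)\overline{\Phi_g(\cE,s)}.
\end{equation}
A tower has $h^0=1$, so $\|P_1\|=1$.

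\begin{lemma}\label{KTF}
We have $\langle P_f,P_g\rangle=\int f(\pi)\overline{g(\pi)}\dd\omega_n(\pi)$. Here $\omega_n$ is the probability measure on unramified generic representations $\pi=\pi_1\boxplus\dots\boxplus\pi_r$ given by
\[
\dd\omega_n=\sum_{r\ge1}\frac{(q-1)^{r-1}}{r!}\sum_{n_1+\dots+n_r=n}\ \prod_{i<j}\frac{q^{-\kappa n_in_j}}{|L(1,\pi_i\times\tilde\pi_j)|^2}\prod_i\dd\nu_{n_i}(\pi_i).
\]
The term $r=1$ gives $\langle\Pi P_f,P_g\rangle$, where $\Pi$ is the projection to cusp forms.
\end{lemma}

\begin{proof}
This is the spectral decomposition \cite{MW2} of $P_1$. The residual spectrum \cite{MW1}, and the Eisenstein series built from it, have no Whittaker coefficients and do not contribute. We only need to explain the constants. If the Whittaker function of an eigenform $\varphi$ contains $W_0$ with coefficient $a(\varphi)$, then unfolding gives $|\langle P_1,\varphi\rangle|^2=|a(\varphi)|^2/(q-1)$.

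For cuspidal $\varphi$, Rankin--Selberg unfolding gives
\[
\sum_{\deg\cE=d-\kappa\binom n2}\frac{|\varphi(\cE)|^2}{|\Aut\cE|}(q^{h^0(\cE)}-1)=|a(\varphi)|^2\sum_{\deg\bla=d}|s_\bla(\pi)|^2.
\]
The last sum is the coefficient of $q^{-ds}$ in $L(s,\pi\times\tilde\pi)$. For large $d$ we have $h^0(\cE)=d-\kappa n^2/2$ on $\cC$. Hence $|a(\varphi)|^2=q^{-\kappa n^2/2}/L^*(\pi)$ when the squared norm of $\varphi$, averaged over degrees, is $1$.

With two blocks, the unitary Eisenstein series is $\sum_{\cA\subset\cE}q^{\chi(\cB,\cA)/2}\varphi_1(\cA)\varphi_2(\cB)$, where $\cB=\cE/\cA$. By \cite{CaSh,Sh}, its first Whittaker coefficient is the contribution of the subbundles $\cA$ that split the tower, divided by the Rankin--Selberg value at $1$. The average number of such splittings is $q^{\chi(\cA,\cB)}$. Also, $|W_0|$ is $q^{\chi(\cA,\cB)/2}$ times the product of the corresponding quantities for the two blocks. Since $\chi(\cA,\cB)+\chi(\cB,\cA)=-\kappa n_1n_2$, we get
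\[
|a|^2=q^{-\kappa n_1n_2}\,|a(\varphi_1)a(\varphi_2)|^2\,|L(1,\pi_1\times\tilde\pi_2)|^{-2}.
\]
With more blocks there is one such factor for each pair.
\end{proof}

\begin{lemma}[A large sieve]\label{LS}
Let $f$ be homogeneous of degree at most $d$, and put $H=(1+d/n)(1+\sqrt d)$. Then $h^0(\cE)\le H$ for every $\cE\in\cC$ in the support of $\Phi_f$. Consequently
\[
\int|f|^2\dd\nu_n\le\|P_f\one_\cC\|^2\le q^H\|f\|^2.
\]
In particular, $q^H\lessapprox1$ if $d\ll N^{7/6}$.
\end{lemma}

\begin{proof}
As $\cE$ has no gap, $\mu_i\ge\mu_1-(i-1)\kappa$. Summing over $i$ and using (P3) gives $\mu_1\le d/n$. A rank $j$ subsheaf of a tower has degree at most $-\kappa\binom j2$. So if $\cE$ has $j$ nonnegative slopes, then $\kappa\binom j2\le d$, and $j\le1+\sqrt d$. Thus $h^0(\cE)\le H$. The rest follows from $\Pi P_f=\Pi(P_f\one_\cC)$, the Cauchy--Schwarz inequality and (P2).
\end{proof}

\section{The mollified second moment}\label{sec:second}

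Consider the antisymmetric polynomial
\[
\Delta_k(x)=\prod_{1\le i<j\le k}(x_i-x_j)(x_i-qx_j)(x_j-qx_i).
\]
For $\ba\in\mathbb Z^k$, let $A_\ba\in\cH$ be the coefficient of $x^\ba$ in $\Delta_k(x)\prod_i\cL(x_i)$. If $k=0$, this is $1$. For a tuple $\br$, let $M_\br=\prod_jM_{r_j}$. These elements are homogeneous, and $A_\ba M_\br$ is a linear combination, with bounded coefficients, of boundedly many products as in Lemma \ref{norms}. In this section we prove the following orthogonality relation.

\begin{proposition}\label{orth}
Let $q\ge11$, fix an integer $K\ge1$, and let $N\le d\le KN^{7/6}$. Let $g=A_\ba M_\br$, where $\ba$ and $\br$ have at most $K$ entries, all $a_i\le0.6N$, and $\deg g\le d$. Then for every $f\in\cH$,
\[
\int f\bar g\dd\nu_n=\langle f,g\rangle+O\big(\|f\|\,e^{-cN^2/d}\big).
\]
\end{proposition}

\subsection{The sums $A_\ba$}

\begin{lemma}\label{columns}
Let $\ba\in\mathbb Z^k$ with all $a_i\le b$, where $b\ge0$, and let $m\ge k$. Then $\Phi^{(m)}_{A_\ba}$ is supported on bundles with $\mu_1\le b+O_k(1)$.
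\end{lemma}

\begin{proof}
The case $k=0$ follows from (P3), so let $k\ge1$. Let $\sigma_x$ denote the collection of Satake parameters $(x_1^{\deg v},\dots,x_k^{\deg v})$. By the Cauchy identity,
\[
\prod_i\cL(x_i)=\sum_\bla q^{-\deg\bla/2}s_\bla(\sigma_x)\,s_\bla .
\]
Only partitions with at most $k$ rows occur. By (P4), it is enough to treat $m=k$.

Put $\xi(w)=w^{-\kappa/2}Z(w)$. We use the completed Borel Eisenstein series
\[
E_x(\cE)=\prod_{i<j}\xi(x_j/x_i)\sum_{\text{flags}}\ \prod_{i=1}^k\big(q^{(k+1)/2-i}x_i\big)^{\deg(\cE_i/\cE_{i-1})}.
\]
It continues to a symmetric rational function of $x$, homogeneous of degree $\deg\cE$. By the constant term formula \cite{MW2}, up to a factor independent of $x$,
\begin{equation}\label{CTE}
\CT E_x(\cA,\cB)=\sum_{\#I=\operatorname{rk}\cA}\ \prod_{i\in I,\,j\notin I}\xi(x_j/x_i)\ E_{x_I}(\cA)\,E_{x_{I^c}}(\cB).
\end{equation}

Let $E_x^\gen(\cE,s)$ be the sum over $\mathsf U(F)\backslash\mathsf P(F)$ of the Whittaker function of $E_x$. By \cite{CaSh}, that function is $\sum_\bla s_\bla(\sigma_x)W_\bla$, times a constant and a fixed monomial in $x$. Thus, for $0\ne s\in H^0(\cE)$ and up to a nonzero scalar and a fixed monomial, $E_x^\gen(\cE,s)$ is a polynomial in $x$, and $\Phi^{(k)}_{A_\ba}(\cE,s)$ is the coefficient of $x^\ba$ in $\Delta_kE_x^\gen(\cE,s)$.

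Expand $E_x$ in a Fourier series along the successive rows of $\mathsf U$, keeping the zero frequency at each step (cf.\ \cite[\S4]{IY}). This gives
\begin{equation}\label{fourier}
E_x(\cE)=E_x^\gen(\cE,s)+\sum_{s\in\cA\subsetneq\cE}(\CT E_x)^\gen(\cA,s;\cE/\cA).
\end{equation}
The sum is over subbundles, and the last $\gen$ is taken in the first variable. It is a finite sum, since the terms with $\deg\cA<-\kappa\binom k2$ vanish.

Say that a function of $x$ is \emph{$t$-large} if it is a Laurent polynomial and each of its monomials has some exponent at least $t-O_k(1)$. We claim that $\Delta_kE_x(\cE)$ and $\Delta_kE_x^\gen(\cE,s)$ are $\mu_1(\cE)$-large. The lemma follows from this claim, which is clear for $k=1$.

Assume the claim in smaller ranks. The factors of $\Delta_k$ linking $I$ to $I^c$ clear the denominators of the $\xi$ in \eqref{CTE}, and what remains of them is a Laurent polynomial with bounded exponents. Hence $\Delta_k\CT E_x(\cA,\cB)$ is $\max(\mu_1(\cA),\mu_1(\cB))$-large, and so is $\Delta_k(\CT E_x)^\gen(\cA,s;\cB)$. By \eqref{fourier}, $\Delta_k(E_x-E_x^\gen)$ is $\mu_1(\cE)$-large.

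In particular, $\Delta_kE_x(\cE)$ is a Laurent polynomial when $H^0(\cE)\ne0$. Twisting by a line bundle shows that this holds for all $\cE$. If $\cE$ has a gap, then $E_x(\cE)$ is a constant term, and $\Delta_kE_x(\cE)$ is $\mu_1(\cE)$-large by the above. Otherwise $\mu_1(\cE)\le\deg\cE/k+k\kappa$, and the same conclusion follows from homogeneity. The claim for $E_x^\gen$ follows by subtraction.
\end{proof}

\subsection{An auxiliary level structure}
In this subsection we work in rank $m\ge2$. For an effective divisor $\fa$ and any divisor $\fb$, define
\[
P_{f,\fa}(\cE,\bar s)=\sum_{\substack{s\in H^0(\cE)\\ s\equiv\bar s\ (\mathrm{mod}\ \fa)}}\Phi_f(\cE,s),
\qquad
[f]_\fb^2=\sum_\cE\frac{q^{h^0(\cE(-\fb))}}{|\Aut\cE|}\sum_s|\Phi_f(\cE,s)|^2.
\]
Here $\bar s$ runs over all sections of $\cE/\cE(-\fa)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{upper}
\|P_{f,\fa}\|\le[f]_\fa .
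\end{equation}

If $\rho\in\cH$ involves no place of $\fa$, then $T_\rho$ is a normal operator on functions of $(\cE,\bar s)$, and $P_{\rho f,\fa}=T_\rho P_{f,\fa}$. Adelically, $P_{f,\fa}$ is a vector of automorphic functions indexed by the vectors modulo $\fa$. Since $\mathsf U$ fixes $s$, each component is the Poincar\'e series of a Whittaker function that is compactly supported modulo $\mathsf U$. So only generic representations occur in it. Each component is also invariant under the stabilizer of a primitive vector modulo $\fa$. By \cite{JPSS}, the representations that occur have conductor at most $\fa$. Therefore
\begin{equation}\label{sup}
\|P_{\rho f,\fa}\|\le\|P_{f,\fa}\|\ \sup\{|\rho(\pi)|:\pi\text{ generic on }GL_m\text{ of conductor}\le\fa\}.
\end{equation}

The next lemma is a converse to \eqref{upper}.

\begin{lemma}\label{converse}
Let $f$ be homogeneous, and let $e>\deg f/m+\kappa+1$ be an integer. If $\fa\ge0$ and $\deg\fb\ge\deg\fa+e+\kappa$, then
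\[
[f]_\fb^2\le\sum_{\fc\ge0,\ \deg\fc=e}\|P_{f,\fa+\fc}\|^2.
\]
\end{lemma}

\begin{proof}
Suppose that $\Phi_f(\cE,s)\ne0$. Write $\cE=\cA\oplus\cB$, where $\cA$ is the subbundle defined by the last gap, or $\cA=0$ if there is no gap. Then $\mu_i(\cE)\ge\mu_1(\cB)-(i-1)\kappa$ for all $i$, so (P3) gives $\mu_1(\cB)\le\deg f/m$. By (P1), the image of $s$ in $\cB$ is nonzero.

Let $\mathcal N$ be a line bundle of degree $e$. Then $\cB^\vee\otimes\mathcal N$ is globally generated, so there is a map $\phi:\cE\to\cB\to\mathcal N$ with $\phi(s)\ne0$. Let $\fc$ be the divisor of $\phi(s)$, and identify $\mathcal N$ with $\cO(\fc)$ so that $\phi(s)=1$.

Any $t\in H^0(\cE(-\fc))=\Hom(\cO(\fc),\cE)$ has image in $\cA$, because $e>\mu_1(\cB)$. So $1+t\circ\phi$ is an automorphism of $\cE$, and it takes $s$ to $s+t$. Hence $\Phi_f(\cE,\cdot)$ is constant on $s+H^0(\cE(-\fc))$, and in particular on the class of $s$ modulo $\fa+\fc$. For this class,
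\[
|P_{f,\fa+\fc}(\cE,\bar s)|^2=q^{h^0(\cE(-\fa-\fc))}\sum_{s'\equiv s}|\Phi_f(\cE,s')|^2.
\]
Finally, $\fb-\fa-\fc$ is linearly equivalent to an effective divisor, so $h^0(\cE(-\fa-\fc))\ge h^0(\cE(-\fb))$. Every point of the support of $\Phi_f$ lies in such a class for some $\fc$, and the lemma follows.
\end{proof}

\subsection{The off-diagonal terms}
Let $\cG$ be the set of rank $n$ bundles with $h^0=1$.

\begin{lemma}\label{offdiag}
For $g$ as in Proposition \ref{orth}, we have $\|\Phi_g^{(n)}\one_{\cG^c}\|\ll e^{-cN^2/d}$.
\end{lemma}

\begin{proof}
Let $\eta>0$ be a small constant, to be chosen in terms of $X$ and $K$. Put
\[
m=\lfloor\eta N^2/d\rfloor,\qquad J=100K,\qquad e=\lfloor Jd/m\rfloor+\kappa+2.
\]
Then $N^{5/6}\ll m\le\eta N$ and $e\ll N^{1/3}$. The number of effective divisors of degree $e$ is $O(q^e)\lessapprox1$. In Steps 1--4 we work in rank $m$. All elements of $\cH$ that occur have degree at most $Jd$, and all sets $S$ have at most $2e+1$ places.

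\smallskip
\emph{Step 1: the places outside $S$.} Let $\pi$ be generic on $GL_m$, unramified outside $S$, with conductor of degree at most $e$. Note that $e\le m$. On the circle $|u|=\exp(-m/d)$, \eqref{RH} gives $|\cL(u,\pi)|^{-1}\le\exp(O(m\log(2d/m)))$. There are $O(T)$ places with $q_v\le T$, so
\[
\log|\cL_S(u,\pi)|\le O\Big(m\sum_{v\in S}q_v^{-1/2}\Big)\le O\big(m\sqrt{\#S}\big)\le O\big(\sqrt{md}\big).
\]
Hence the coefficients of $1/\cL^S(u,\pi)$ of degree at most $d$ are bounded by
\[
\Lambda=\exp(C\sqrt{md})\le\exp(C\sqrt\eta\,N),
\]
where $C$ does not depend on $\eta$. Fix $\eta<1/(10\kappa)$ so small that $\Lambda^K\le q^{N/200}$.

\smallskip
\emph{Step 2: the places in $S$.} Consider multiplication by the coefficient of $u^t$ in $1/\cL_S(u)$. It acts only on the tensor factors at $S$. By Pieri's rule, its matrix in the Schur basis has entries $0$ and $\pm q^{-t/2}$. The number of $\bla$ supported on $S$ with $\deg\bla\le Jd$ is at most $\exp(O(\sqrt{d\,\#S}))\lessapprox1$. So in these degrees the operator has norm $\lessapprox q^{-t/2}$.

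Now let $\rho'$ be a product of boundedly many such coefficients, possibly for different sets $S$, of total degree $t$. Then $\|\rho'A_\ba\|\lessapprox q^{-t/2}$. By (P3), every bundle in the support of $\Phi_{\rho'A_\ba}$ contains with colength $t$ a bundle in the support of $\Phi_{A_\ba}$. Such a modification raises $h^0(\cE(-\fb))$ by at most $t$, so the two powers of $q^t$ cancel in $[\rho'A_\ba]_\fb$.

On the support of $\Phi_{A_\ba}$ we have $h^0(\cE)\le1+\deg A_\ba\le KN$. By Lemma \ref{columns}, we also have $h^0(\cE(-\fb))=0$ there if $\deg\fb\ge0.7N$. Thus
\begin{equation}\label{local}
[\rho'A_\ba]_\fb\lessapprox q^{KN/2}\quad(\fb\ge0),
\qquad
[\rho'A_\ba]_\fb\lessapprox1\quad(\deg\fb\ge0.7N).
\end{equation}

\smallskip
\emph{Step 3: a crude bound.} Let $\#S\le e+1$. Let $\rho$ be a product of at most $JK$ coefficients of $1/\cL^S$, each of degree at most $d$, and let $\rho'$ be as in Step 2. We claim that
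\begin{equation}\label{crude}
[\rho\rho'A_\ba]_\fb\lessapprox\Lambda^{JK}q^{KN/2}\qquad(\deg\fb\ge e+\kappa).
\end{equation}
By Lemma \ref{converse} with $\fa=0$, it is enough to bound $\|P_{\rho\rho'A_\ba,\fc}\|$ for each effective $\fc$ of degree $e$. Let $S_1$ be the union of $S$ and the support of $\fc$. Since $\cL^S=\cL^{S_1}\cL_{S_1\setminus S}$, the element $\rho$ is a sum of $N^{O(1)}$ products $\rho_1\rho_2$. Here $\rho_1$ is a product of at most $JK$ coefficients of $1/\cL^{S_1}$, and $\rho_2$ is a product of coefficients of $1/\cL_{S_1\setminus S}$. By \eqref{sup}, Step 1, \eqref{upper} and \eqref{local},
\[
\|P_{\rho_1\rho_2\rho'A_\ba,\fc}\|\le\Lambda^{JK}[\rho_2\rho'A_\ba]_\fc\lessapprox\Lambda^{JK}q^{KN/2}.
\]
This proves \eqref{crude}.

\smallskip
\emph{Step 4: interpolation.} Let $\fa$ be the least multiple of one fixed place with $\deg\fa\ge0.7N$. Let $\fc$ be effective of degree $e$, and let $S$ be the support of $\fa+\fc$. Write $M_\br$ as a sum of $N^{O(1)}$ products $\rho\rho'$, where $\rho$ and $\rho'$ are products of at most $K$ coefficients of $1/\cL^S$ and $1/\cL_S$ respectively.

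Put $\varphi=P_{\rho'A_\ba,\fa+\fc}$. By \eqref{upper}, \eqref{local} and \eqref{crude},
\[
\|\varphi\|\lessapprox1,\qquad
\|T_\rho^J\varphi\|\le[\rho^J\rho'A_\ba]_{\fa+\fc}\lessapprox\Lambda^{JK}q^{KN/2}.
\]
H\"older's inequality for the spectral measure of the normal operator $T_\rho$ gives
\[
\|T_\rho\varphi\|\le\|\varphi\|^{1-1/J}\|T_\rho^J\varphi\|^{1/J}\lessapprox\Lambda^Kq^{N/200}\le q^{N/100}.
\]
Hence $\|P_{g,\fa+\fc}\|\lessapprox q^{N/100}$ for every $\fc$. By Lemma \ref{converse},
\begin{equation}\label{markov}
[g]_\fb\lessapprox q^{N/100}\qquad\text{if }\deg\fb=\lceil0.75N\rceil.
\end{equation}

\smallskip
\emph{Step 5: return to rank $n$.} Write $\Phi_g^{(m)}=\Phi'+\Phi''$, where $\Phi'$ is the restriction to the bundles with $\mu_1\le0.8N$. If $\mu_1(\cE)>0.8N$, then Riemann--Roch for the first Harder--Narasimhan piece gives $h^0(\cE(-\fb))\ge0.05N-O(1)$. So $\|\Phi''\|^2\lessapprox q^{-0.03N}$ by \eqref{markov}. By (P4),
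\[
\Phi_g^{(n)}=\cI^{n-m}\Phi'+\cI^{n-m}\Phi''+\Phi^{(n)}_{g-g_{\le m}}.
\]
The first term is supported on successive extensions of $\cO,\Omega^{-1},\dots,\Omega^{m+1-n}$ and $\cE\otimes\Omega^{m-n}$, with $\mu_1(\cE)\le0.8N$. Since $\kappa(n-m)\ge0.9N$, only the first of these pieces has sections. So the first term is supported on $\cG$. By (P2) and Lemma \ref{norms}, the other two terms have norm $O(q^{-N/100}+N^{O(1)}q^{-m/4})$.
\end{proof}

\subsection{The contribution of the Eisenstein series}
This is the only place where we need $q\ge11$.

\begin{lemma}\label{eis}
For $g$ as in Proposition \ref{orth}, we have $\|(1-\Pi)P_g\|\ll q^{-N/100}$.
\end{lemma}

\begin{proof}
We bound the integral of $|g|^2$ against the terms $r\ge2$ in Lemma \ref{KTF}. Note that each $\nu_j$ has mass at most $1$.

First suppose that all $n_i\le0.9n$, so that $\sum_{i<j}n_in_j\ge n^2/20$. By \eqref{RS},
\[
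\frac{q^{-\kappa n_in_j}}{|L(1,\pi_i\times\tilde\pi_j)|^2}\le\vartheta^{\kappa n_in_j},
\qquad
\vartheta=\frac{2(1+1/q)}{q(1-q^{-1/2})^4}<0.84 .
\]
These terms therefore have total mass at most $(2q)^n\vartheta^{n^2/10}$. By \eqref{RH}, $|g(\pi)|\le\exp(O(N\log N))$. So they contribute $O(e^{-cn^2})$.

In the remaining terms, $\pi=\pi'\boxplus\sigma$, where $\pi'$ is cuspidal of rank $n-j$, $\sigma$ is generic of rank $j$, and $1\le j<n/10$. For $q\ge11$ we have $(\sqrt q-1)^2\ge q^{0.7}$. By \eqref{RS} with $p=0$, the measure is at most
\begin{equation}\label{eismeasure}
q(\sqrt q-1)^{-2\kappa j(n-j)}\dd\nu_{n-j}(\pi')\dd\omega_j(\sigma)
\le q^{1-0.63jN}\dd\nu_{n-j}(\pi')\dd\omega_j(\sigma).
\end{equation}

By \eqref{RH}, the coefficients of $1/\cL(u,\sigma)$ of degree at most $d$ are bounded by $N^{O(j)}$. Let $k$ be the number of entries of $\ba$. We claim that the coefficients of $\Delta_k(x)\prod_i\cL(x_i,\sigma)$ with all exponents at most $0.6N$ are bounded by $q^{0.3jN}N^{O(j)}$.

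It is enough to prove this for $\det(x_i^l\cL(x_i,\sigma))_{1\le i\le k,\,0\le l<k}$. The relevant coefficients of each entry are at most $q^{0.3N}N^{O(j)}$. Let $Q(u)=\prod_{i\le p}(1-q^{1/2}w_iu)$ be the factor in \eqref{RH} for $\sigma$, so that $p\le j$. If $p\ge k$, the claim is immediate. Otherwise, replace the basis $u^l$ by $1,u,\dots,u^{p-1},Q,uQ,\dots,u^{k-p-1}Q$. This multiplies the determinant by a number of modulus at least $1$. The relevant coefficients in the last $k-p$ columns are now at most $N^{O(j)}$, and the claim follows.

Since $\cL(u,\pi)=\cL(u,\pi')\cL(u,\sigma)$, we obtain
\[
|g(\pi)|\le q^{0.3jN}N^{O(j)}\sum_h|h(\pi')|,
\]
where $h$ runs over $N^{O(1)}$ products as in Lemma \ref{norms}, of degree at most $d$. By Lemmas \ref{norms} and \ref{LS}, $\int|h|^2\dd\nu_{n-j}\lessapprox1$. By \eqref{eismeasure}, the total contribution is $\lessapprox\sum_{j\ge1}q^{-0.03jN}N^{O(j)}$, which is $O(q^{-N/50})$.
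\end{proof}

\subsection{The diagonal term}
We now prove Proposition \ref{orth}. The measure $\nu_n$ is invariant under the twists by $e^{i\theta\deg\det}$, so we may assume that $f$ is homogeneous of the same degree as $g$. Put $E=(1-\Pi)P_g$. Since $\Pi P_g$ is supported on $\cC$,
\[
\int f\bar g\dd\nu_n=\langle P_f\one_{\cC\cap\cG},P_g\rangle+\langle P_f\one_{\cC\setminus\cG},P_g\rangle-\langle P_f\one_\cC,E\rangle.
\]
By Lemma \ref{LS} and the Cauchy--Schwarz inequality, the last two terms are $\lessapprox\|f\|(\|\Phi_g\one_{\cG^c}\|+\|E\|)$ in absolute value. By \eqref{diag}, the first term is $\langle\Phi_f,\Phi_g\one_{\cC\cap\cG}\rangle$. Moreover,
\[
\|\Phi_g\one_{\cG\setminus\cC}\|=\|P_g\one_{\cG\setminus\cC}\|\le\|E\|.
\]
Using (P2), we conclude that
\[
\Big|\int f\bar g\dd\nu_n-\langle f,g\rangle\Big|\lessapprox\|f\|\big(\|\Phi_g\one_{\cG^c}\|+\|E\|+\|g-g_{\le n}\|\big).
\]
Now apply Lemmas \ref{offdiag}, \ref{eis} and \ref{norms}. The factor $\exp(O(N^{3/4}))$ is harmless, because $N^2/d\gg N^{5/6}$. \qed

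\section{The mollified higher moments}\label{sec:higher}

In this section we prove Proposition \ref{mollified}. Let $k=\#\bal$ and $l=\#\bbe$. Put $x_i=q^{-\alpha_i}$ for $i\le k$, and $x_{k+i}=q^{\beta_i}$ for $i\le l$. Let $y$ and $y'$ run over the variables $q^{-\gamma}$ and $q^{-\delta}$. Define
\[
G=\prod_{j>k}x_j^N\int R_\pi\dd\nu_n,
\qquad
Y_I=\prod_{j\notin I}x_j^N\ \frac{\prod_{i\in I,\,j\notin I}Z(x_i/x_j)\prod_{y,y'}Z(yy')}{\prod_{i\in I,\,y'}Z(x_iy')\prod_{j\notin I,\,y}Z(y/x_j)},
\]
where $I$ runs over the $k$-element subsets of $\{1,\dots,k+l\}$. Then $\sum_IY_I=\cM\prod_{j>k}x_j^N$, and this sum is symmetric in $x$.

The polynomial $u^N\cL(1/u,\tilde\pi)$ is a constant multiple of $\cL(u,\pi)$. So $G$ is also symmetric in $x$, and it is a polynomial of degree at most $N$ in each $x_i$. Let $\Delta=\Delta_{k+l}$. We estimate the coefficient of $x^\ba y^\br y'^{\br'}$ in $\Delta(G-\sum_IY_I)$, when all entries of $\br$ and $\br'$ are at most $d$. By antisymmetry, we may assume that $a_1<\dots<a_{k+l}$. Let $I_0=\{1,\dots,k\}$.

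\subsection{The term $I_0$}
We can write $\Delta$ as the product of $\Delta_k(x_1,\dots,x_k)$, $\Delta_l(x_{k+1}^{-1},\dots,x_{k+l}^{-1})$ and a fixed Laurent polynomial. Hence the coefficient in $\Delta G$ is a fixed linear combination of integrals
\[
\int A_{\ba'}M_\br\,\overline{A_{\ba''}M_{\br'}}\dd\nu_n,
\qquad a_i'=a_i+O(1),\quad a_i''=N-a_{k+i}+O(1).
\]
Because $\ba$ is increasing, at least one of $\ba'$ and $\ba''$ has all its entries at most $N/2+O(1)$. The corresponding factor has degree $O(d)$, so Proposition \ref{orth} applies to it or, after conjugation, to the integral with the two factors exchanged. The integral and the inner product both vanish unless the two factors have the same degree.

We may therefore replace each integral by the inner product, with an error $O(N^{O(1)}e^{-cN^2/d})$ by Lemma \ref{norms}. By \eqref{cauchy}, the result is exactly the coefficient in $\Delta Y_{I_0}$.

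\subsection{The other terms}
The product $\Delta\prod_{i\in I,\,j\notin I}Z(x_i/x_j)$ is a fixed Laurent polynomial. The coefficient of $w^t$ is $O(1)$ in $Z(w)$, and $O((t+1)^{O(1)}q^{-t/2})$ in $1/Z(w)$. So the coefficient in $\Delta Y_I$ is
\[
\ll N^{O(1)}q^{-w_I/2},\qquad w_I=\sum_{i\in I}|a_i|+\sum_{j\notin I}|N-a_j|.
\]
It vanishes unless $a_i\ge-O(1)$ for $i\in I$ and $a_j\le N+O(1)$ for $j\notin I$.

Let $\dist(\ba)$ be the $\ell^1$-distance from $\ba$ to $[0,N]^{k+l}$. If $I\ne I_0$, there are $i\in I$ and $j\notin I$ with $a_j<a_i$, and hence $w_I\ge N+\dist(\ba)$.

Suppose next that $\dist(\ba)$ exceeds a suitable constant. Then the coefficient in $\Delta G$ is zero. If the coefficient in $\Delta Y_{I_0}$ is not zero, then $a_i>N$ for some $i\in I_0$, or $a_j<0$ for some $j\notin I_0$. In both cases $w_{I_0}\ge N+\dist(\ba)$.

Altogether, the coefficient in $\Delta(G-\sum_IY_I)$ is
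\[
\ll N^{O(1)}e^{-cN^2/d}q^{-\dist(\ba)/2}.
\]
Sum this over $\ba$, in the region $q^{-0.3}\le|x_i|\le q^{0.3}$. We find that the coefficient of $y^\br y'^{\br'}$ in $\Delta(G-\sum_IY_I)$ is
\begin{equation}\label{withDelta}
\ll N^{O(1)}e^{-cN^2/d}\prod_i\max(1,|x_i|^N).
\end{equation}

\subsection{Division by $\Delta$}\label{divide}
In this region the factors $x_i-qx_j$ are bounded away from $0$. An antisymmetric holomorphic function is divisible by $\prod_{i<j}(x_i-x_j)$, so $\sum_IY_I$ is holomorphic there.

Given $x$ with $q^{-1/4}\le|x_i|\le q^{1/4}$, choose by the pigeonhole principle a number $t\asymp1/N$ such that no $|x_i-x_j|$ lies in $[t/2,\,3(k+l)t]$. Consider the product of the circles with centres $x_j$ and radii $jt$. On it we have $|\Delta|\ge N^{-O(1)}$, and each $|x_j|^N$ changes by a bounded factor. By the maximum principle, \eqref{withDelta} also holds without the factor $\Delta$. Dividing by $\prod_{j>k}|x_j|^N$ gives Proposition \ref{mollified}. \qed

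\section{The negative moments}\label{sec:neg}

Since our mollifiers have degree greater than $N$ by a power of $N$, we can control $1/L$ pointwise. Let $\|\cL\|_\infty$ be the maximum of $|\cL(u,\pi)|$ on $|u|=1$.

\begin{lemma}\label{pointwise}
Let $\pi$ be in the family, let $d=\lfloor N^{7/6}\rfloor$, and define $V$ by
\[
e^V=N^4\,\|\cL\|_\infty\max_{0\le r\le d}|M_r(\pi)|.
\]
Then $|\cL(u,\pi)|\ge e^{-CV}$ for $|u|\le\exp(-N^{-2})$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
All zeros of $\cL(u)=\cL(u,\pi)$ lie on the unit circle, so $4\log N\le V\ll N\log N$. Put $\epsilon_0=V/d$ and $\epsilon_1=V/N$. Then $\epsilon_0\le1$.

Let $M(u)=\sum_{r\le d}M_r(\pi)u^r$. The polynomial $\cL M-1$ has at most $N$ terms. They have degree above $d$ and coefficients at most $N^{-3}e^V$. So for $|u|\le e^{-\epsilon_0}$ we have $|\cL M-1|\le\frac12$ and $|M|\le\frac12e^V$. Hence $|\cL(u)|\ge e^{-V}$ in this disc.

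Now fix $\theta$, and let $e^{i\theta_j}$ be the eigenvalues of $\Theta_\pi$. Then
\[
\Psi(\epsilon):=\log|\cL(e^{-\epsilon+i\theta})|+\frac{N\epsilon}2
=\frac12\sum_{j=1}^N\log\Big(4\sinh^2\frac\epsilon2+4\sin^2\frac{\theta+\theta_j}2\Big)
\]
is a convex function of $t(\epsilon)=\log\sinh(\epsilon/2)$. We have $\Psi(\epsilon_0)\ge-V$ and $\Psi(\epsilon_1)\le\frac32V$. Also $t(\epsilon_1)-t(\epsilon_0)\ge\log(d/N)\gg\log N$. For $N^{-2}\le\epsilon\le\epsilon_0$ we have $t(\epsilon_0)-t(\epsilon)\ll\log N$, and convexity gives
\[
\Psi(\epsilon)\ge\Psi(\epsilon_0)-\frac{t(\epsilon_0)-t(\epsilon)}{t(\epsilon_1)-t(\epsilon_0)}\big(\Psi(\epsilon_1)-\Psi(\epsilon_0)\big)\ge-O(V).
\]
Since $N\epsilon\le V$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{negative}]
We have $Z(yy')\ll N^2$, and the factors $1/Z$ in $Y_I$ are bounded. So $\Delta Y_I\ll N^{O(1)}\prod_i\max(1,|x_i|^N)$. The argument of \S\ref{divide} then gives $\cM\ll N^{O(1)}\cQ$.

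Fix an integer $K\ge1$. By this bound and Proposition \ref{mollified} with no denominators, $\int|\cL(u,\pi)|^{2K}\dd\nu_n\ll N^{O(1)}$ for $|u|=1$. As $\cL$ has degree $N$, it follows that $\int\|\cL\|_\infty^{2K}\dd\nu_n\ll N^{O(1)}$. By Proposition \ref{orth} with $f=g=M_r^K$, and Lemma \ref{norms}, we have $\int|M_r|^{2K}\dd\nu_n\ll N^{O(1)}$ for $r\le N^{7/6}$.

Therefore $\int e^{KV}\dd\nu_n\ll N^{O(1)}$ for every fixed $K$. Finally, $|\cL(u,\pi)|\le e^V\max(1,|u|^N)$ for all $u$. Together with Lemma \ref{pointwise}, this gives $|R_\pi|\le\cQ\,e^{O(V)}$, and the proposition follows.
\end{proof}

\section{The pair correlation}

We finish with the proof of Corollary \ref{pair}. Take one shift of each kind, and put $x=q^{-\alpha}$, $x'=q^{-\beta}$ and $w=xx'$. Then
\[
\cM=\frac{Z(w)Z(yy')}{Z(xy')Z(x'y)}+w^N\frac{Z(1/w)Z(yy')}{Z(y/x)Z(y'/x')}.
\]
Fix a small $\epsilon>0$. Apply $x\partial_x\,x'\partial_{x'}$ to Theorem \ref{main} at a point with $y=x$, $y'=x'$ and $|x|=|x'|=q^{-\epsilon}$, using Cauchy's estimate for the error term. On the left, the terms with unequal powers of $x$ and $x'$ vanish, by invariance under twists. We obtain
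\[
\sum_{j\ge1}w^j\int|\tr\Theta_\pi^j|^2\dd\nu_n
=(w\partial_w)^2\log Z(w)+w^N\frac{Z(w)Z(1/w)}{\varrho^2}+O_\epsilon\big(N^{O(1)}e^{-cN\sqrt\epsilon}\big)
\]
on the circle $|w|=q^{-2\epsilon}$, with $c$ independent of $\epsilon$. Here $\log Z(w)=\sum_j\#X(\mathbb F_{q^j})q^{-j}w^j/j$.

Extracting the coefficient of $w^j$ multiplies the error by at most $q^{2\epsilon BN}$. If $\epsilon$ is small enough in terms of $B$, this gives the first equality. For the second, note that $Z(w)Z(1/w)/\varrho^2+w/(1-w)^2$ has at most a simple pole at $w=1$ and is invariant under $w\mapsto1/w$. It is therefore holomorphic in $1/q<|w|<q$, so $c_t=-\max(t,0)+O(1)$. Since $\#X(\mathbb F_{q^j})=q^j+O(q^{j/2})$, the corollary follows. \qed

\end{document}
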